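\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{Statement}{Statement}
\newtheorem{Proposition}[Statement]{Proposition}
\newtheorem{Theorem}[Statement]{Theorem}
\newtheorem{Conjecture}[Statement]{Conjecture}
\newtheorem{Corollary}[Statement]{Corollary}
\newtheorem{Claim}[Statement]{Claim}
\newtheorem{Lemma}[Statement]{Lemma}
\newcommand{\cl}{\operatorname{cl}}

\title{The Aharoni--Berger conjecture\\ up to a polylogarithmic term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Aharoni and Berger conjectured that if the ground set of two matroids can be covered by $k$ independent sets in each of them, then it can be covered by $k+1$ common independent sets. They proved that $2k$ sets suffice. Recently, Arndt, Moseley, Pruhs, Swamy and Zlatin obtained the bound $k+O(k^{4/5}\log^{1/5}n)$, where $n$ is the number of elements.

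We show that $k+O(\log^5 r)$ common independent sets suffice, where $r$ is the smaller of the two ranks. The matroids are arbitrary, and the error term does not depend on $k$. The proof gives a deterministic polynomial-time algorithm. Hence the covering number of two matroids, whose exact computation is intractable, can be approximated within an additive polylogarithmic term.
\end{abstract}

\section{Introduction}

We study how many common independent sets are needed to cover the ground set of two matroids. The terminology is collected in Section \ref{prelim}.

For a single matroid, a theorem of Edmonds determines the smallest number of independent sets covering the ground set. For two matroids, the larger of the two individual covering numbers is an obvious lower bound. It is attained for two partition matroids by K\H{o}nig's edge-coloring theorem and, more generally, for two strongly base orderable matroids by a result of Davies and McDiarmid \cite{dm}. It is not attained for the cycle matroid of $K_4$ together with the partition of its edges into perfect matchings. In fact, B\'erczi and Schwarcz \cite{bs} showed that deciding whether the bound is attained is intractable. H\"orsch, Kaiser and Kriesell \cite{hkk} proved that this question is NP-hard even for a graphic matroid and a partition matroid; see also B\'erczi, Cs\'aji and Kir\'aly \cite{bck}.

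Nevertheless, the lower bound is believed to be almost correct. The following conjecture is attributed in \cite{abz} to Aharoni and Berger \cite{ab}. It implies the two conjectures of \cite{hkk} on factorizations into rainbow bases.

\begin{Conjecture}\label{abconj}
Let $M$ and $N$ be matroids on a ground set $E$ which can be covered by $k_1$ independent sets of $M$ and by $k_2$ independent sets of $N$, where $k_1\leq k_2$. Then $\max\{k_1+1,k_2\}$ common independent sets suffice to cover $E$.
\end{Conjecture}

Let $k=k_2$. By topological methods, Aharoni and Berger \cite{ab} proved that $2k$ sets suffice, and Berger and Guo \cite{bg} improved this to $k_1+k_2$. In the setting of Rota's basis conjecture, Montgomery and Sauermann \cite{ms} obtained the bound $(1+o(1))k$. Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{ampsz} then showed by randomized rounding that $k+O(k^{4/5}\log^{1/5}|E|)$ sets suffice for any two matroids.

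Our main result has an error term which is independent of $k$ and polylogarithmic in the rank.

\begin{Theorem}\label{main}
Let $k\geq 1$ and $r\geq 2$ be integers and let $M$ and $N$ be matroids on a ground set $E$ with $|E|\leq kr$. Suppose that $E$ can be covered by $k$ independent sets of $M$ and by $k$ independent sets of $N$. Then $E$ can be partitioned into
$$k+O(\log^5 r)$$
common independent sets. Given independence oracles, such a partition can be found by a deterministic polynomial-time algorithm.
\end{Theorem}

The implied constant is absolute. Note that the condition $|E|\leq kr$ holds automatically when one of the two matroids has rank at most $r$. As the individual covering numbers can be computed efficiently, we obtain the following counterpart to the hardness results above.

\begin{Corollary}\label{approx}
Given two loopless matroids on the same ground set, one of which has rank at most $r$ with $r\geq 2$, we can find in polynomial time a covering by common independent sets whose size exceeds the optimum by $O(\log^5 r)$.
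\end{Corollary}

Taking a partition matroid for $N$ gives part $(a)$ of the next statement. Part $(b)$ follows because a rainbow independent set extends greedily to a rainbow basis when the partition classes are $n$ bases of a matroid of rank $n$. It sharpens the covering theorem of \cite{ms}.

\begin{Corollary}\label{rainbow}
\begin{enumerate}[(a)]
\item Let $M$ be a matroid of rank $r\geq 2$ whose ground set is the disjoint union of $k$ bases, and consider a partition of its elements into classes of size at most $k$. Then $M$ can be covered by $k+O(\log^5 r)$ rainbow independent sets.
\item Any $n\geq 2$ disjoint bases of a matroid of rank $n$ can be covered by $n+O(\log^5 n)$ bases that contain one element from each of them.
\end{enumerate}
\end{Corollary}

Theorem \ref{main} does not settle Conjecture \ref{abconj}. It improves on the bound $2k$ once $k$ exceeds a constant multiple of $\log^5 r$, and on the bound of \cite{ampsz} once $k$ exceeds a constant multiple of $\log^6 r$.

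Let us outline the proof. We may assume that $E$ is the disjoint union of $k$ bases in both matroids, and we remove common independent sets one at a time. A common basis always exists, but removing it can destroy many of the disjoint bases, as happens for a star in a complete graph. We therefore look for sets which are almost bases and whose removal destroys only polylogarithmically many disjoint bases. Such a set misses a few dimensions, and we must prevent these losses from accumulating in a small part of either matroid. The key step is Lemma \ref{key}. It finds a suitable set inside any prescribed subset $S$, with a loss that depends only on the \emph{smaller} of the two ranks of $S$. We apply it to the parts of the matroids which have lost most so far.

Several ingredients come from earlier work. Splitting a matroid along the tight sets of a fractional solution is the iterative refinement technique of Linhares, Olver, Swamy and Zenklusen \cite{losz}, which is also used in \cite{ampsz}. Breaking long alternating paths in order to respect side constraints appears in the work of Chekuri, Vondr\'ak and Zenklusen \cite{cvz}. We further use principal partitions \cite{fuj} and a standard exponential potential.

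Section \ref{prelim} contains the notation and the known results we rely on. In Section \ref{one}, we show how to find a single removable set. In Section \ref{cover}, we iterate this to prove Theorem \ref{main}. Section \ref{conc} lists some open problems.

\section{Definitions and preliminaries}\label{prelim}

We fix the notation in Section \ref{nota} and recall some classical theorems in Section \ref{classic}. Section \ref{flags} describes the way in which we split a matroid into pieces.

\subsection{Notation}\label{nota}

All matroids are finite, and $\log$ denotes the logarithm to base 2. The rank function and the closure operator of a matroid $M$ are denoted by $r_M$ and $\cl_M$. A set is \emph{rainbow} with respect to a partition if it meets every class at most once.

A set is \emph{$j$-independent} if it is the union of $j$ independent sets. It is a \emph{$j$-basis} if it is the union of $j$ pairwise disjoint bases; these bases form a \emph{factorization} of it.

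Let $E$ be the ground set of $M$. We write $\mathbf 1_X$ for the characteristic vector of $X\subseteq E$ and $v(X)$ for $\sum_{e\in X}v_e$. The \emph{base polytope} $P(M)$ consists of the nonnegative vectors $v\in\mathbb R^E$ with $v(E)=r_M(E)$ and $v(F)\leq r_M(F)$ for all flats $F$. A flat $F$ is \emph{tight} for a vector $v\in jP(M)$ if $v(F)=jr_M(F)$. It is tight for a $j$-basis $X$ if it is tight for $\mathbf 1_X$. In this case, it is tight for every basis in every factorization of $X$.

\subsection{Basic matroid properties}\label{classic}

The first statement collects the covering and packing theorems of Edmonds and the matroid union theorem; see \cite[Chapter 42]{sch}.

\begin{Proposition}\label{union}
Let $M$ be a matroid on $E$, let $X\subseteq E$ and let $j$ be a positive integer.
\begin{enumerate}[(a)]
\item $X$ is $j$-independent if and only if $|Y|\leq jr_M(Y)$ for all $Y\subseteq X$.
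\item $X$ contains a $j$-basis if and only if $|X-F|\geq j(r_M(E)-r_M(F))$ for all flats $F$.
\item The $j$-independent sets are the independent sets of a matroid.
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{fraction}
Suppose that $X$ contains a $j$-basis and that $S\subseteq X$ is $J$-independent, where $J\geq j$. Then $X$ contains a $j$-basis with at least $\frac jJ|S|$ elements in $S$.
\end{Proposition}
\begin{proof}
Partition $S$ into $J$ independent sets and extend the union of the $j$ largest ones by Proposition \ref{union} $(c)$.
\end{proof}

Part $(a)$ of the next statement is Edmonds' matroid intersection theorem, and $(b)$ is a standard property of the augmenting path algorithm; see \cite[Chapter 41]{sch}. Part $(c)$ is due to Kundu and Lawler \cite{kl}.

\begin{Proposition}\label{inter}
Let $M$ and $N$ be matroids on $E$ and let $W\subseteq E$.
\begin{enumerate}[(a)]
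\item The maximum size of a common independent subset of $W$ is the minimum of $r_M(W_M)+r_N(W_N)$ over all partitions $(W_M,W_N)$ of $W$.
\item Every common independent subset of $W$ is spanned in both matroids by some common independent subset of $W$ of maximum size.
\item For any common independent sets $T_M$ and $T_N$, there is a common independent set $T\subseteq T_M\cup T_N$ with $T_M\subseteq\cl_M(T)$ and $T_N\subseteq \cl_N(T)$.
\end{enumerate}
\end{Proposition}

For a $j$-basis $X$ of $M$ with $j\geq 2$, we define
$$Q(M,X)=\{y\in P(M):\mathbf 1_X-y\in (j-1)P(M)\}.$$
This is the intersection of two integral base polyhedra. Edmonds' polymatroid intersection theorem \cite[Chapter 46]{sch} and Proposition \ref{union} $(a)$ therefore give the following.

\begin{Proposition}\label{integral}
The polytope $Q(M,X)$ is integral and contains $\frac1j\mathbf 1_X$. Its integer points are the characteristic vectors of the bases $A\subseteq X$ for which $X-A$ is a $(j-1)$-basis.
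\end{Proposition}

\subsection{Flags}\label{flags}

Let $M$ be a loopless matroid on $E$. A \emph{flag} of $M$ is a chain $\Gamma$ of flats $\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_h=E$. Its \emph{links} are the sets $L=F_a-F_{a-1}$. We regard $L$ as the loopless matroid $(M|F_a)/F_{a-1}$, denote its rank by $\rho(L)$, and write $L^-$ for $F_{a-1}$. If $G$ is a flat of $L$, then $L^-\cup G$ is a flat of $M$. Hence a flag of $L$ can be inserted into $\Gamma$. A flag is \emph{tight} for a vector or a $j$-basis if all its flats are.

We write $M_\Gamma$ for the direct sum of the links. The following facts are immediate from submodularity and will be used without reference. The matroids $M$ and $M_\Gamma$ have the same rank. If $\Gamma\subseteq\Gamma'$, then $r_{M_{\Gamma'}}\leq r_{M_\Gamma}\leq r_M$; in particular, a set which is independent in $M_{\Gamma'}$ is independent in $M_\Gamma$ and in $M$. The $j$-bases of $M_\Gamma$ are the $j$-bases of $M$ for which $\Gamma$ is tight.

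The next statement is the usual uncrossing argument.

\begin{Proposition}\label{uncross}
Let $v\in jP(M)$ and let $\Gamma$ be an inclusionwise maximal flag that is tight for $v$. If $F$ is a tight flat and $L$ is a link of $\Gamma$, then $F\cap L=\emptyset$ or $v$ vanishes on $L-F$.
\end{Proposition}
\begin{proof}
The sets $Y$ with $v(Y)=jr_M(Y)$ are closed under union and intersection, so $Y=L^-\cup(F\cap L)$ is one of them. Hence $\cl_M(Y)$ is a tight flat and $v$ vanishes on $\cl_M(Y)-Y$. By maximality, $\cl_M(Y)$ equals $L^-$ or $L^-\cup L$. These two cases give the two alternatives.
\end{proof}

A set $X$ is \emph{uniform of density $d$} on a link $L$ if $|X\cap L|=d\rho(L)$ and $|Y|\leq d\,r_L(Y)$ for all $Y\subseteq X\cap L$. By Proposition \ref{union}, the set $X\cap L$ is then $\lceil d\rceil$-independent in $L$ and contains a $\lfloor d\rfloor$-basis of $L$. We need the following form of the principal partition \cite{fuj}.

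\begin{Proposition}\label{principal}
Suppose that $X$ contains a $b$-basis of $M$ and that $|Y|\leq d\,r_M(Y)$ for all $Y\subseteq X$. Then $M$ has a flag such that, on each link, $X$ is uniform of some density between $b$ and $d$.
\end{Proposition}
\begin{proof}
Choose a nonempty flat $F_1$ maximizing $|X\cap F_1|/r_M(F_1)$, contract it, and repeat. Then $X$ is uniform on every link and the densities are nonincreasing. The first is at most $d$, and the last is at least $b$ by Proposition \ref{union} $(b)$.
\end{proof}

\section{Removable common independent sets}\label{one}

Throughout this section and Section \ref{epochsec}, $M$ and $N$ are loopless matroids of rank $r\geq 2$ on the same ground set $E$, and
$$\ell=\lceil\log r\rceil+1\geq 2.$$
In Section \ref{similar}, we construct factorizations in $M$ and in $N$ that almost agree on a given set. The error depends on the ranks of this set in both matroids. In Section \ref{smaller}, we remove the dependence on one of the two ranks.

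\subsection{Two factorizations that almost agree}\label{similar}

We first remove one basis from each matroid. The two bases may disagree, but the disagreements are paid for by new flats that are tight for the remainder. For $S\subseteq E$ and a flag $\Gamma$, let $n_S(\Gamma)$ be the number of links of $\Gamma$ that meet $S$.

\begin{Lemma}\label{step}
Let $S\subseteq E$ and $j\geq 1$. Let $X$ and $X'$ be $j$-bases of $M$ and $N$, and let $\Gamma$ and $\Gamma'$ be flags of $M$ and $N$ that are tight for $X$ and $X'$, respectively. Then there are bases $A\subseteq X$ of $M$ and $A'\subseteq X'$ of $N$ and flags $\Gamma_+\supseteq\Gamma$ and $\Gamma'_+\supseteq\Gamma'$ such that
\begin{enumerate}[(i)]
\item $X-A$ is a $(j-1)$-basis of $M$ for which $\Gamma_+$ is tight,
\item $X'-A'$ is a $(j-1)$-basis of $N$ for which $\Gamma'_+$ is tight,
\item at most $30(\ell+5)d$ elements of $S\cap X\cap X'$ lie in exactly one of $A$ and $A'$, where
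$$d=n_S(\Gamma_+)-n_S(\Gamma)+n_S(\Gamma'_+)-n_S(\Gamma').$$
\end{enumerate}
\end{Lemma}
\begin{proof}
For $j=1$, take $A=X$ and $A'=X'$ and keep the flags. So let $j\geq2$ and put $Q=Q(M,X)\times Q(N,X')$.

We describe a rounding procedure. Initially, all elements of $S\cap X\cap X'$ are \emph{tied}, and the current point is $(\frac1j\mathbf 1_X,\frac1j\mathbf 1_{X'})$. In each iteration, we intersect the smallest face of $Q$ containing the current point with the hyperplanes $y_e=y'_e$ for all tied $e$, and we move to a vertex $(y,y')$ of this polytope. Thus integral coordinates never change and tight flats stay tight. We keep four flags
$$\Sigma,\quad \Gamma_+,\quad \Sigma',\quad \Gamma'_+,$$
which we extend in each iteration to maximal flags that are tight for $y$, $\mathbf 1_X-y$, $y'$ and $\mathbf 1_{X'}-y'$, respectively. The first two start as $\Gamma$ and the last two as $\Gamma'$. This is possible, since a flat that is tight for $X$ is tight for both $y$ and $\mathbf 1_X-y$, and likewise for $X'$.

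If some tied element has a fractional value, we \emph{cut} one such element according to a rule given below. This means that it is no longer tied. Then we start the next iteration. Otherwise, we pass to an integer point $(\mathbf 1_A,\mathbf 1_{A'})$ of the smallest face of $Q$ containing $(y,y')$, and stop. By Proposition \ref{integral}, this point exists and satisfies $(i)$ and $(ii)$. The bases $A$ and $A'$ agree on all elements that are still tied. Hence it remains to bound the number of cuts. From now on, $d$ refers to the final flags.

With the vertex $(y,y')$ of an iteration, we associate a graph $H$. Its \emph{inner vertices} are the links of $\Sigma$ and $\Sigma'$, together with those links of $\Gamma_+$ and $\Gamma'_+$ that are disjoint from $S$. Links of different flags count as different vertices. The edges are the fractional variables, as follows.
\begin{itemize}
\item For a tied element $e$, we regard $y_e=y'_e$ as a single variable. It joins the links of $\Sigma$ and $\Sigma'$ that contain $e$.
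\item Any other variable $y_e$ joins the link of $\Sigma$ containing $e$ to the link of $\Gamma_+$ containing $e$ if the latter is disjoint from $S$, and to a new leaf otherwise.
\item The other variables $y'_e$ are treated in the same way, using $\Sigma'$ and $\Gamma'_+$.
\end{itemize}
The graph $H$ is bipartite, as the links of $\Sigma$ and $\Gamma'_+$ can be put on one side and those of $\Sigma'$ and $\Gamma_+$ on the other. The variables at an inner vertex have an integral sum, so no inner vertex has degree 1.

We partition the edges of $H$ into \emph{segments} by placing two edges in the same segment whenever they meet at a vertex of degree 2. A segment is either \emph{closed}, that is, an even cycle all of whose vertices have degree 2, or it is \emph{open}, that is, a trail with two ends.

\begin{Claim}\label{fewseg}
The graph $H$ has at most $3d$ segments and at most $10r$ edges.
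\end{Claim}
\begin{proof}
Let $s$ be the number of segments. Consider the perturbations of the fractional variables that preserve the sum at every inner vertex. The equations at the vertices of degree 2 leave one degree of freedom for each segment, and there are at most $2s/3$ vertices of larger degree. Hence these perturbations form a space of dimension at least $s/3$.

Now require in addition that the sums on the links of $\Gamma_+$ and $\Gamma'_+$ meeting $S$ be preserved. Since $\Gamma\subseteq\Sigma$ and $\Gamma'\subseteq\Sigma'$, the sum on each link of $\Gamma$ and $\Gamma'$ is preserved already. So each such link meeting $S$ makes one of the new equations redundant, and at most $d$ equations are needed.

If $s>3d$, there is therefore a nonzero perturbation that preserves the sums on all links of all four flags. By Proposition \ref{uncross}, it preserves every inequality of $Q$ that holds with equality at $(y,y')$. It also respects the ties. This contradicts the choice of $(y,y')$ as a vertex.

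Finally, there are at most $4r$ inner vertices and $d\leq 2r$. So the number of edges is at most $s+4r\leq 10r$.
\end{proof}

We can now state the rule for cutting. We take a segment with the largest number of tied edges, list its tied edges in their order along the segment, and cut a middle one. For a closed segment, the list may start anywhere.

Let $f$ denote the number of tied edges of $H$. This number never increases.

\begin{Claim}\label{phase}
For every integer $q\geq 1$, at most $30d$ cuts are made while $q/2<f\leq q$.
\end{Claim}
\begin{proof}
By Claim \ref{fewseg}, we may assume that $d\geq1$. Put $b=\lfloor q/(30d)\rfloor$. Whenever such a cut is made, the chosen list has at least $f/(3d)>5b$ entries. Hence there are at least $2b$ entries on either side of the element being cut. Let the \emph{window} of the cut consist of this element and the $b$ nearest entries on either side. The window avoids the first $b$ and the last $b$ entries of the list.

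If two edges meet at a vertex of degree 2, their values sum to 1 from then on. So they become integral at the same time, and until then they keep meeting at a vertex of degree 2. Further, the two variables that result from a cut end in leaves as long as they are fractional, because the cut element belongs to $S$. It follows that an element of an earlier window which is still a tied edge lies on an open segment, and is among the first $b$ or the last $b$ tied edges of that segment.

Hence the windows are pairwise disjoint. They lie in a set of at most $q$ elements, and each has size $2b+1>q/(30d)$. The claim follows.
\end{proof}

Whenever a cut is made, we have $1\leq f\leq 10r$. This range is covered by at most $\ell+5$ intervals $(q/2,q]$ with $q$ a power of 2. So Claim \ref{phase} yields $(iii)$.
\end{proof}

Since the flags only grow, the total number of disagreements is bounded independently of $j$.

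\begin{Lemma}\label{agree}
Let $X$ be a $j$-basis of $M$, let $X'$ be a $j$-basis of $N$ and let $S\subseteq X\cap X'$. Then there are factorizations $(A_1,\dots,A_j)$ of $X$ and $(A'_1,\dots,A'_j)$ of $X'$ such that
$$\Big|S-\bigcup_{i=1}^j(A_i\cap A'_i)\Big|\leq 30(\ell+5)\big(r_M(S)+r_N(S)\big).$$
\end{Lemma}
\begin{proof}
Starting with the trivial flags, apply Lemma \ref{step} $j$ times with the same set $S$, each time to the remainders and flags just obtained. An element of $S$ that lies in no $A_i\cap A'_i$ is counted in $(iii)$ at the first step in which it belongs to one of the two bases. Elements of distinct links form an independent set, so $n_S(\Gamma)\leq r_M(S)$ for every flag $\Gamma$ of $M$, and similarly for $N$. Hence the values of $d$ sum to at most $r_M(S)+r_N(S)$.
\end{proof}

\subsection{A bound in terms of the smaller rank}\label{smaller}

The following is the main lemma of the article.

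\begin{Lemma}\label{key}
Let $j>33\ell^2$, let $X$ be a $j$-basis of $M$, let $X'$ be a $j$-basis of $N$ and let $S\subseteq X\cap X'$. Then there is a common independent set $I\subseteq S$ such that
$$|I|\geq\frac{|S|-2000\,\ell^3\min\{r_M(S),r_N(S)\}}{j},$$
the set $X-I$ contains a $(j-33\ell^2)$-basis of $M$, and the set $X'-I$ contains a $(j-33\ell^2)$-basis of $N$.
\end{Lemma}

In the proof, we greedily set aside a few small sets $Z_i$. We then apply Lemma \ref{agree} only to the elements captured by their span, which has small rank. The maximality of the sets $Z_i$ will show that they can replace all other elements.

\begin{proof}
By symmetry, we may suppose that the minimum is $x=r_N(S)$. Put $m=4\ell^2$ and $j_i=j-8i$ for $0\leq i\leq m$.

We construct growing flags of $M$ and $N$, and write $M_i$ and $N_i$ for the direct sums of their links at time $i$. We also construct a $j_i$-basis $X_i$ of $M_i$, a $j_i$-basis $X'_i$ of $N_i$ and a set $\Psi_i\subseteq E$. We put $S_i=S\cap X_i\cap X'_i$. Initially, the flags are trivial, $X_0=X$, $X'_0=X'$ and $\Psi_0=\emptyset$.

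In round $i$, for $i=0,\dots,m-1$, we choose an inclusionwise maximal set $Z_i\subseteq S_i-\Psi_i$ with the following properties:
\begin{enumerate}[(a)]
\item $Z_i$ is independent in $M_i/\Psi_i$,
\item $Z_i$ is $4$-independent in $N_i$,
\item $X_i-Z_i$ contains a $j_{i+1}$-basis of $M_i$, and $X'_i-Z_i$ contains a $j_{i+1}$-basis of $N_i$.
\end{enumerate}
We put $\Psi_{i+1}=\cl_{M_i}(\Psi_i\cup Z_i)$. Using Proposition \ref{fraction}, we choose $j_{i+1}$-bases $X_{i+1}\subseteq X_i-Z_i$ of $M_i$ and $X'_{i+1}\subseteq X'_i-Z_i$ of $N_i$, each of which misses at most $8|S_i|/j_i$ elements of $S_i-Z_i$. Finally, we extend the two flags to maximal flags that are tight for $X_{i+1}$ and $X'_{i+1}$, respectively.

We have $|Z_i|\leq 4x$ by $(b)$, and $|S_i|\leq j_ix$ because $S_i\subseteq X'_i$. Hence $|S_i-S_{i+1}|\leq 20x$, and we obtain
\begin{equation}\label{sizes}
|S_m|\geq|S|-20mx\qquad\text{and}\qquad r_{M_m}(\Psi_m)\leq\sum_{i<m}|Z_i|\leq 4mx.
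\end{equation}

We say that $e\in S_i-Z_i$ is \emph{blocked} in round $i$ if $Z_i\cup\{e\}$ violates $(c)$.

\begin{Claim}\label{blocked}
Every element is blocked in at most $2\ell$ rounds.
\end{Claim}
\begin{proof}
Let $e$ be blocked in round $i$, say because of $M_i$; the argument for $N_i$ is the same. Let $L$ be the link of $M_i$ containing $e$. By Proposition \ref{union} $(b)$, there is a flat $G$ of $L$ with $e\notin G$ such that
$$|(X_i\cap L)-Z_i-G|=j_{i+1}z,\qquad\text{where }z=\rho(L)-r_L(G).$$
On the other hand, $|(X_i\cap L)-G|\geq j_iz$. As $Z_i$ is $4$-independent in both $M_i$ and $N_i$, we get $8z\leq|Z_i\cap L|\leq4\rho(L)$. So $z\leq\rho(L)/2$.

The set $X_{i+1}$ must contain all $j_{i+1}z$ elements of $(X_i\cap L)-Z_i-G$. Thus $e\in X_{i+1}$, and the flat $L^-\cup G$ is tight for $X_{i+1}$. By Proposition \ref{uncross}, the link of $M_{i+1}$ containing $e$ lies in $L-G$. It therefore contains at most $j_{i+1}z$ elements of $X_{i+1}$, so its rank is at most $z$.

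Hence, each time $e$ is blocked, the rank of one of its two links is at least halved. This happens at most $2\log r$ times.
\end{proof}

We now apply Lemma \ref{agree} to the matroids $M_m$ and $N_m$, the sets $X_m$ and $X'_m$, and the subset $S_m\cap\Psi_m$. Let $U$ be the set of elements of $S_m\cap\Psi_m$ on which the two factorizations disagree. By \eqref{sizes}, we have $|U|\leq30(\ell+5)(4m+1)x$. As $\ell\geq 2$, this gives $20mx+|U|\leq 2000\ell^3x$.

By averaging, there are bases $A$ and $A'$ with the same index in the two factorizations such that $C=(A'\cap S_m)-U$ satisfies
$$|C|\geq\frac{|S_m|-|U|}{j_m}\geq\frac{|S|-2000\ell^3x}{j}.$$
Note that $C\cap\Psi_m\subseteq A\cap A'$. Put
$$W=(C\cap\Psi_m)\cup Z_0\cup\dots\cup Z_{m-1}.$$
The set $W$ is disjoint from the $(j_m-1)$-bases $X_m-A$ and $X'_m-A'$, and $j_m-1\geq j-33\ell^2$. Hence it suffices to find a common independent subset of $W$ of size $|C|$. By Proposition \ref{inter} $(a)$, the following claim finishes the proof.

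\begin{Claim}
For every partition $(W_M,W_N)$ of $W$, we have $r_M(W_M)+r_N(W_N)\geq|C|$.
\end{Claim}
\begin{proof}
Put $Z_m=\emptyset$. For $0\leq i\leq m$, let
$$G_i=\cl_N\big(W_N\cup(A'-C)\cup(C\cap\Psi_i)\big)\qquad\text{and}\qquad w_i=r-r_N(G_i).$$
As $|A'-C|=r-|C|$, we have
$$r-w_i\leq r_N(W_N)+r-|C|+|C\cap\Psi_i\cap W_M|.$$
The set $C\cap\Psi_i\subseteq A$ is independent in $M_i$. So $(a)$ yields
$$r_M(W_M)\geq r_{M_i}(W_M)\geq|C\cap\Psi_i\cap W_M|+|Z_i\cap W_M|.$$
Together, these inequalities give
$$r_M(W_M)+r_N(W_N)\geq|C|+|Z_i\cap W_M|-w_i.$$
It is thus enough to find an index $i$ with $|Z_i\cap W_M|\geq w_i$.

If $w_m=0$, we take $i=m$. Otherwise, $r\geq w_0\geq\dots\geq w_m\geq1$. As $m=\ell\cdot4\ell$ and $2^\ell>r$, there are indices $p$ and $q=p+4\ell\leq m$ with $w_q\geq w_p/2$.

Scan the elements of $A'$ link by link, in the order of the final flag of $N$. Let $Y$ consist of those which are not spanned in $N$ by $G_q$ and the elements scanned before them. Then $|Y|=w_q$ and $Y\subseteq C-\Psi_q$. By Claim \ref{blocked}, there is a round $i$ with $p\leq i<q$ in which at most half of the elements of $Y$ are blocked. Let $Y'$ consist of the elements of $Y$ that are not blocked in round $i$.

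Fix a partition of $Z_i$ into four independent sets $J_1,\dots,J_4$ of $N_i$, and consider some $e\in Y'$. Since $e\in S_i-\Psi_{i+1}$, we have $e\notin Z_i$, and $Z_i\cup\{e\}$ satisfies $(a)$. It also satisfies $(c)$, so it violates $(b)$ by the maximality of $Z_i$. By Proposition \ref{union} $(a)$, the element $e$ is then spanned in $N_i$ by a set $Z\subseteq Z_i$ with $|Z|=4r_{N_i}(Z)$. Each $J_a$ must contain a basis of $Z$. We conclude that each of $J_1,\dots,J_4$ spans $Y'$ in $N_i$.

Now let $L$ be a link of $N_i$. As $A'$ is a basis of $N_m$, the set $A'\cap L^-$ spans $L^-$ in $N$, and it was scanned before $A'\cap L$. Hence $Y'\cap L$ is independent in $N/(G_q\cup L^-)$. Since it is spanned in $N$ by $(J_a\cap L)\cup L^-$, at least $|Y'\cap L|$ elements of $J_a\cap L$ lie outside $G_q$. As $W_N\subseteq G_q$, these elements belong to $W_M$. Summing over $L$ and $a$, we obtain
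$$|Z_i\cap W_M|\geq4|Y'|\geq2w_q\geq w_p\geq w_i.\qedhere$$
\end{proof}
This proves the lemma.
\end{proof}

\section{Covering by common independent sets}\label{cover}

In Section \ref{epochsec}, we use Lemma \ref{key} to reduce the covering numbers of both matroids by a constant fraction, at a polylogarithmic cost. In Section \ref{final}, we deduce Theorem \ref{main}.

\subsection{Removing many sets}\label{epochsec}

Put $D=2000\ell^4$.

\begin{Lemma}\label{epoch}
Suppose that $E$ is a $j$-basis of both $M$ and $N$, where $j\geq1000D$, and let $\tau=\lfloor j/100\rfloor$. Then there are $\tau$ pairwise disjoint common independent sets whose removal leaves a set that is $(j-\tau+D)$-independent in both matroids.
\end{Lemma}
\begin{proof}
Put $\beta=67\ell^3$ and $\varepsilon=6D/j$. We remove the sets one at a time, and we write $E_t$ for the remainder after $t$ steps. We maintain a growing flag in each matroid, and we write $M_t$ and $N_t$ for the direct sums of their links. We keep the following invariant.

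\begin{itemize}
\item[$(*)$] On every link $L$ of $M_t$ or $N_t$, the set $E_t$ is uniform of some density $d(L)$ with $|d(L)-(j-t)|\leq D$.
\end{itemize}

For $t=0$, this holds with the trivial flags. For $t=\tau$, it implies the lemma. Every link $L$ also carries a \emph{load} $\lambda(L)\geq0$, which is initially zero and records the losses that $L$ has suffered.

Suppose that $(*)$ holds for some $t<\tau$. In each of the two matroids, sort the links by nonincreasing load. A \emph{prefix} is the union of an initial segment of one of these two lists. Its rank $\rho(\Phi)$ is the sum of the ranks of its links.

\begin{Claim}\label{next}
There is a common independent set $T\subseteq E_t$ of $M_t$ and $N_t$ such that
\begin{enumerate}[(i)]
\item for every link $L$, the set $(E_t-T)\cap L$ contains at least $d(L)-\beta$ disjoint bases of $L$,
\item $|T\cap\Phi|\geq(1-2\varepsilon)\rho(\Phi)$ for every prefix $\Phi$.
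\end{enumerate}
\end{Claim}
\begin{proof}
For each of the two matroids and each $p\in\{0,\dots,\ell-1\}$, we select the largest prefix of rank at most $2^p$, which may be empty. We treat these $2\ell$ prefixes one after another. For each selected prefix $\Phi$, we set aside a common independent set $I_\Phi\subseteq\Phi$ of $M_t$ and $N_t$.

Let $V$ be what remains of $E_t$ after $g$ prefixes have been treated. We ensure that, for every link $L$, the set $V\cap L$ contains a $b(L)$-basis of $L$, where
$$b(L)=\lfloor d(L)\rfloor-33\ell^2g.$$
For $g=0$, this follows from $(*)$. Put $j'=j-t-D-\beta$ and $J=j-t+D$. Then $j/2\leq j'\leq b(L)\leq J$ for all $g\leq 2\ell$, and $E_t$ is $J$-independent in $M_t$ and $N_t$.

Let $\Phi$ be the next selected prefix, say in $N_t$, and put $x=\rho(\Phi)$. In each link $L$ of $N_t$, take $j'$ of the $b(L)$ disjoint bases. Their union $X'$ is a $j'$-basis of $N_t$ with $|X'\cap\Phi|=j'x$.

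In each link $L$ of $M_t$, use Proposition \ref{fraction} to choose a $b(L)$-basis in $V\cap L$ that contains at least a fraction $b(L)/J$ of $X'\cap\Phi\cap L$. From a factorization of it, take the $j'$ bases that contain the most elements of $X'\cap\Phi$. The union $X$ of these bases over all links is a $j'$-basis of $M_t$. The set $S=X\cap X'\cap\Phi$ satisfies $|S|\geq (j'/J)\,j'x$ and $r_{N_t}(S)\leq x$.

Let $I_\Phi$ be the set given by Lemma \ref{key} for $M_t$, $N_t$, $X$, $X'$ and $S$. As $\beta+2000\ell^3\leq D$, we have
$$|I_\Phi|\geq\Big(\frac{j'}{J}-\frac{2000\ell^3}{j'}\Big)x\geq\Big(1-\frac{2D+\beta+2000\ell^3}{j'}\Big)x\geq(1-\varepsilon)x.$$
In every link $L$, the $b(L)-j'$ bases that were not taken avoid $I_\Phi$, and Lemma \ref{key} supplies $j'-33\ell^2$ further ones. So the property of $V$ is maintained.

Let $W$ be the union of the sets $I_\Phi$. As $33\ell^2\cdot 2\ell+1\leq\beta$, every subset $T$ of $W$ satisfies $(i)$.

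The selected prefixes of $N_t$ form a chain. We run through them in increasing order and apply Proposition \ref{inter} $(b)$ to $W\cap\Phi$ each time. Since $N_t$ is the direct sum of its links, enlarging the span of an independent set cannot decrease the number of its elements in a link. We thus obtain a common independent set $T_N\subseteq W$ with $|T_N\cap\Phi|\geq|I_\Phi|$ for all selected prefixes $\Phi$ of $N_t$. In the same way, we obtain a set $T_M$ for $M_t$. Proposition \ref{inter} $(c)$ now gives a common independent set $T\subseteq W$ with $|T\cap\Phi|\geq(1-\varepsilon)\rho(\Phi)$ for all selected prefixes in both matroids.

Finally, every nonempty prefix $\Phi$ is contained in a selected prefix $\Phi'$ of the same matroid with $\rho(\Phi')\leq2\rho(\Phi)$. Hence
$$\rho(\Phi)-|T\cap\Phi|\leq\rho(\Phi')-|T\cap\Phi'|\leq2\varepsilon\rho(\Phi),$$
which is $(ii)$.
\end{proof}

We put $E_{t+1}=E_t-T$. For every link $L$, let $h(L)=\rho(L)-|T\cap L|$. By Claim \ref{next} $(i)$ and Proposition \ref{principal}, we can split $L$ into links $L'$ on which $E_{t+1}$ is uniform, with
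$$d(L)-\beta\leq d(L')\leq d(L).$$
We call them the \emph{children} of $L$; there may be just one. This defines $M_{t+1}$ and $N_{t+1}$. Each child receives the load
$$\lambda(L')=\lambda(L)+\frac{h(L)}{\rho(L)}.$$
The next two claims will allow us to verify $(*)$ for $t+1$.

\begin{Claim}\label{loads}
All loads at time $t+1$ are at most $\ell+D/5$.
\end{Claim}
\begin{proof}
Fix one of the two matroids and let $\Omega_t=\sum_L\rho(L)2^{\lambda(L)}$, where the sum runs over its links at time $t$. By Claim \ref{next} $(ii)$, the sum of $h(L)-2\varepsilon\rho(L)$ over any initial segment of the sorted list is nonpositive. As the loads are nonincreasing along this list, summation by parts gives $\sum_Lh(L)2^{\lambda(L)}\leq2\varepsilon\Omega_t$. Using $2^u\leq1+u$ for $0\leq u\leq1$, we obtain
$$\Omega_{t+1}\leq\Omega_t+\sum_Lh(L)2^{\lambda(L)}\leq(1+2\varepsilon)\Omega_t.$$
The same holds for all earlier steps, and $\Omega_0=r$. So every load is at most
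$$\log\Omega_{t+1}\leq\log r+3\varepsilon\tau\leq\ell+D/5.\qedhere$$
\end{proof}

\begin{Claim}\label{change}
Let $L'$ be a child of $L$, and put $\delta(L')=d(L')-d(L)+1$. Then
$$-2\beta\log\frac{\rho(L)}{\rho(L')}\ \leq\ \delta(L')\ \leq\ 2\frac{h(L)}{\rho(L)}+2\beta\log\frac{\rho(L)}{\rho(L')}.$$
\end{Claim}
\begin{proof}
Write $\rho=\rho(L)$ and $\rho'=\rho(L')$. Every child $L''$ of $L$ satisfies $|\delta(L'')|\leq\beta$. This settles the case $\rho'\leq\rho/2$, so suppose that $\rho'>\rho/2$. Counting the elements of $E_{t+1}\cap L$ gives $\sum_{L''}\rho(L'')\delta(L'')=h(L)$. Therefore
$$\Big|\delta(L')-\frac{h(L)}{\rho'}\Big|\leq\beta\,\frac{\rho-\rho'}{\rho'}\leq2\beta\Big(1-\frac{\rho'}{\rho}\Big)\leq2\beta\log\frac{\rho}{\rho'}.$$
As $0\leq h(L)/\rho'\leq 2h(L)/\rho$, the claim follows.
\end{proof}

Let $L'$ be a link at time $t+1$. We sum the inequalities of Claim \ref{change} over the steps leading from the initial link $E$ to $L'$. The logarithms telescope, and Claim \ref{loads} yields
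$$|d(L')-(j-t-1)|\leq2\lambda(L')+2\beta\log r\leq\frac{2D}{5}+2\ell+134\ell^4\leq D.$$
So $(*)$ holds for $t+1$, and the lemma follows by induction.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{final}

We first record that the matroids can always be brought into the form required by Lemma \ref{epoch}.

\begin{Proposition}\label{pad}
Let $E$ be $j$-independent in two matroids $M$ and $N$ on $E$, and let $|E|\leq jr$. Then there are matroids $\tilde M$ and $\tilde N$ of rank $r$ on a set $\tilde E\supseteq E$ such that $\tilde E$ is a $j$-basis of both, and every common independent set of $\tilde M$ and $\tilde N$ meets $E$ in a common independent set of $M$ and $N$.
\end{Proposition}
\begin{proof}
If the rank of $M$ exceeds $r$, truncate $M$ to rank $r$. By Proposition \ref{union} $(a)$, the set $E$ stays $j$-independent. If the rank is less than $r$, add coloops until it is $r$. Now partition $E$ into $j$ independent sets, complete each of them to a basis using new parallel copies of elements, and restrict the matroid to the union of these bases. Do the same for $N$. In both cases there are $jr-|E|$ elements outside $E$, and we identify them by an arbitrary bijection.
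\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{pad}, we may assume that $M$ and $N$ have rank $r$ and that $E$ is a $k$-basis of both.

We first apply Lemma \ref{agree} with $S=X=X'=E$. If $A_i\neq A'_i$, then $A_i$ contains an element on which the two factorizations disagree. Hence $A_i$ is a common basis for all but at most $60(\ell+5)r$ indices $i$. We remove these common bases. Each of them lowers $k$ by one, so it suffices to treat the case $k\leq60(\ell+5)r$.

Start with $j=k$. As long as $j\geq1000D$, we apply Proposition \ref{pad} and Lemma \ref{epoch} to the uncovered elements. This uses $\tau=\lfloor j/100\rfloor$ common independent sets and replaces $j$ by
$$j-\tau+D\leq\Big(1-\frac1{200}\Big)j.$$
There are $O(\log (k+1))=O(\ell)$ such rounds. In each of them, the number of sets used exceeds the decrease of $j$ by $D$. So at most $k+O(\ell D)$ sets are used in total.

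At the end, we are left with a set of at most $jr$ elements that is $j$-independent in both matroids, where $j<1000D$. By Propositions \ref{union} $(a)$ and \ref{inter} $(a)$, each subset $W$ of it contains a common independent set of size at least $|W|/j$. By repeatedly removing a largest common independent set, we cover it with at most $j\ln(jr)+1=O(\ell D)$ further sets. As $\ell D=O(\log^5r)$, the bound follows.

It remains to discuss the running time. We may assume that $k$ and $r$ are at most $\max\{2,|E|\}$, so all ground sets have polynomial size. The procedure in Lemma \ref{step} cuts a new element in every iteration but the last. Its polytopes are defined by inequalities with small integer coefficients, which can be separated by submodular function minimization. Hence a vertex can be found in polynomial time \cite{gls}. Maximal tight flags and the flags of Proposition \ref{principal} can also be found by submodular function minimization. The conditions $(a)$--$(c)$ in Lemma \ref{key} are closed under taking subsets and can be tested by the matroid union algorithm, so the sets $Z_i$ can be built greedily. All remaining steps are applications of the matroid union and matroid intersection algorithms, and the number of steps is polynomial.
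\end{proof}

\section{Conclusion}\label{conc}

We have shown that the obvious lower bound for covering two matroids by common independent sets is correct up to an additive term that is polylogarithmic in the rank. We have not tried to optimize the exponent. Conjecture \ref{abconj} itself remains open, and the following weaker form of it seems a natural next step.

\begin{Conjecture}
There is a constant $c$ such that $k+c$ common independent sets suffice in the setting of Theorem \ref{main}.
\end{Conjecture}

A proof along the present lines would need a new idea. Both the maximum load in Claim \ref{loads} and the sum of the errors in Claim \ref{change} depend on the rank, even if the losses in Lemma \ref{key} were reduced to constants.

Further, the sets we construct are in general not bases. It would be interesting to know whether the packing analogue of Theorem \ref{main} holds.

\begin{Conjecture}
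There is a constant $c$ such that any two matroids of rank $r\geq2$ whose common ground set is a $k$-basis of both have $k-O(\log^cr)$ pairwise disjoint common bases.
\end{Conjecture}

\begin{thebibliography}{99}
\bibitem{ab} R. Aharoni, E. Berger, The intersection of a matroid and a simplicial complex, Transactions of the American Mathematical Society, 358, 4895--4917, 2006.
\bibitem{abz} R. Aharoni, E. Berger, R. Ziv, The edge covering number of the intersection of two matroids, Discrete Mathematics, 312, 81--85, 2012.
\bibitem{ampsz} S. Arndt, B. Moseley, K. Pruhs, C. Swamy, M. Zlatin, Approximation algorithms for matroid-intersection coloring with applications to Rota's basis conjecture, preprint, arXiv:2604.03735, 2026.
\bibitem{bck} K. B\'erczi, G. Cs\'aji, T. Kir\'aly, On the complexity of packing rainbow spanning trees, Discrete Mathematics, 346(4), 113297, 2023.
\bibitem{bs} K. B\'erczi, T. Schwarcz, Complexity of packing common bases in matroids, Mathematical Programming, 188, 1--18, 2021.
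\bibitem{bg} E. Berger, H. Guo, Coloring the intersection of two matroids, Proceedings of the American Mathematical Society, 153(10), 4145--4154, 2025.
\bibitem{cvz} C. Chekuri, J. Vondr\'ak, R. Zenklusen, Multi-budgeted matchings and matroid intersection via dependent rounding, Proceedings of SODA 2011, 1080--1097, 2011.
\bibitem{dm} J. Davies, C. McDiarmid, Disjoint common transversals and exchange structures, Journal of the London Mathematical Society (2), 14, 55--62, 1976.
\bibitem{fuj} S. Fujishige, Theory of principal partitions revisited, in: Research Trends in Combinatorial Optimization, Springer, 127--162, 2009.
\bibitem{gls} M. Gr\"otschel, L. Lov\'asz, A. Schrijver, Geometric Algorithms and Combinatorial Optimization, Springer, 1988.
\bibitem{hkk} F. H\"orsch, T. Kaiser, M. Kriesell, Rainbow bases in matroids, arXiv:2206.10322, 2022.
\bibitem{kl} S. Kundu, E. L. Lawler, A matroid generalization of a theorem of Mendelsohn and Dulmage, Discrete Mathematics, 4, 159--163, 1973.
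\bibitem{losz} A. Linhares, N. Olver, C. Swamy, R. Zenklusen, Approximate multi-matroid intersection via iterative refinement, Mathematical Programming, 183, 397--418, 2020.
\bibitem{ms} R. Montgomery, L. Sauermann, Asymptotically-tight packing and covering with transversal bases in Rota's basis conjecture, preprint, arXiv:2508.05601, 2025.
\bibitem{sch} A. Schrijver, Combinatorial Optimization: Polyhedra and Efficiency, Springer, 2003.
\end{thebibliography}
\end{document}
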